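# Partitioning triples: every order type below $\omega^\omega$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that $\omega_1\to(\alpha,n)^3$ for all $\alpha<\omega^\omega$ and $n<\omega$. The same holds for the real line and for every non-special partial order. The largest order type previously obtained was $\omega\cdot2+1$, even for $n=4$.

## 1. Introduction

Let $P$ be a partial order. The relation $P\to(\alpha,n)^3$ says that every red–blue colouring of the three-element chains of $P$ has a red chain of type $\alpha$ or a blue chain of size $n$. A chain is red (blue) if all its triples are. The relation $P\to(\omega)^1_\omega$ says that in every partition of $P$ into countably many pieces, some piece contains an increasing $\omega$-sequence.

A problem going back to Erdős and Rado [ER] asks whether $\omega_1\to(\alpha,n)^3$ for all $\alpha<\omega_1$ and $n<\omega$. Its general form asks the same for every $P$ with $P\to(\omega)^1_\omega$; see [J2]. The known results, for finite $m,n$, are these.

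- Erdős and Rado [ER] proved $\mathbb R\to(\omega+m,4)^3$.
- Milner and Prikry proved $\omega_1\to(\omega+m,4)^3$ [MP1] and $\omega_1\to(\omega\cdot2+1,4)^3$ [MP2].
- Jones proved $\omega_1\to(\omega+m,n)^3$ [J1] and $\omega_1\to(\omega\cdot2+1,n)^3$ [J3].
- Jones [J2] proved $P\to(\omega\cdot 2+1,4)^3$ and $P\to(\omega+m,n)^3$ whenever $P\to(\omega)^1_\omega$.

To my knowledge these are the best results so far, and $\omega_1\to(\omega\cdot2+2,4)^3$ was the first open case. We settle every case below $\omega^\omega$.

**Theorem A.** If $P\to(\omega)^1_\omega$, then $P\to(\alpha,n)^3$ for all $\alpha<\omega^\omega$ and $n<\omega$. In particular this holds for $P=\omega_1$ and $P=\mathbb R$.

On $\omega_1$ we obtain more.

**Theorem B.** Let $S\subseteq\omega_1$ be stationary, and colour $[S]^3$ with no blue set of size $n$. Let $1\le k<\omega$.

(a) Under $\mathrm{MA}(\aleph_1)$ there are a closed $A\subseteq S$ of type $\omega^k+1$ and a stationary $B\subseteq S$ above $A$ such that $A\cup\{z\}$ is red for every $z\in B$.

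(b) In ZFC, for every $\beta<\omega_1$, the same holds with $B$ a closed set of type $\beta+1$.

The cases $\alpha\ge\omega^\omega$ of the Erdős–Rado problem are not settled here.

**Method and credit.** The proof of Theorem B follows the scheme that Andrews, Goldbring, Hachtman, Keisler and Marker [AGHKM] used for scattered sentences: meet $\aleph_1$ requirements using Martin's axiom, and then transfer a $\Sigma^1_1$ consequence to the ground model. In the partition calculus this scheme goes back to Baumgartner and Hajnal [BH], and it was used by Milner, Prikry and Jones. We construct a ccc poset that adds a long red set. Theorem A needs only countably many of its dense sets, so for that theorem the generic filter exists outright.

The poset is built from iterated ultrafilters that we call *perfect towers*. They combine reflection into elementary submodels with a finite-depth analogue of the Galvin–Glazer idempotent ultrafilters. Their existence is the main new step. It is proved in Section 5 by induction along a variant of Buchholz's hydra game [Bu]. Section 6 classifies triples by interleaving patterns, in the tradition of Specker and Larson, and shows that every pattern is red. Section 7 contains the forcing.

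## 2. Sites

We work in either of two settings.

1. $T=\omega_1$ and $S\subseteq T$ is stationary.
2. $S=T$ is a non-special tree (not a countable union of antichains) in which every node has countably many predecessors.

Fix $n\ge3$ and a colouring $c$ of the three-element chains of $S$ with no blue chain of size $n$. Both settings have the following property.

**(PD)** Suppose $g(u)<u$ and $h(u)\in\omega$ for every non-minimal $u\in S$. Then there are non-minimal $u'<u$ in $S$ with $g(u')=g(u)$ and $h(u')=h(u)$.

In setting 1 this follows from Fodor's lemma. In setting 2 it follows from Todorčević's pressing-down lemma: a regressive map on a non-special tree is constant on a non-special set ([T1]; see also [Br]).

Fix a regular $\theta>2^{\aleph_0}$ with $T,S,c\in H:=H(\theta)$. A *site* is a pair $m=(M_m,u_m)$ such that

- $M_m$ is a countable elementary submodel of $H$ containing $T,S,c$;
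- $u_m\in S$, and every predecessor of $u_m$ belongs to $M_m$.

Write $m'<m$ if $m'\in M_m$ and $u_{m'}<u_m$. This implies $M_{m'}\subseteq M_m$, so the relation is transitive. A relation on $H$ is *$m$-definable* if it is definable over $(H,\in)$ with parameters in $M_m$. Any finite list of such definitions is coded by an element of $M_m$.

A set $Z$ of sites is *large* if, for all functions $f,F$ on $Z$ with $f(m)\in M_m$ and $F(m)\in H$, there are $m'<m$ in $Z$ with
$$f(m')=f(m)\quad\text{and}\quad F(m')\in M_m .$$
Otherwise $Z$ is *small*.

**Lemma 1.** The set of all sites is large. If $Z$ is large and $g(m)\in M_m$ for $m\in Z$, then $g$ is constant on a large set. The small sets form a $\sigma$-ideal.

*Proof.* Let $f,F$ be defined on all sites. We choose countable $N_u\prec H$ by recursion on $u\in T$. Put $M_u=\bigcup_{v<u}N_v$. If $u\in S$ is not minimal in $T$, then $m_u=(M_u,u)$ is a site. Let $N_u$ contain $T,S,c,u,M_u$, and also $F(m_u)$ when this is defined. Enumerate each $N_u$. Then $f(m_u)$ is the $h(u)$-th element of $N_{g(u)}$ for some $g(u)<u$ and $h(u)\in\omega$. By (PD) we get the required pair $m_{u'}<m_u$.

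Suppose that each fibre $g^{-1}(a)$ is small, with witnesses $f_a,F_a$. Then $f(m)=(g(m),f_{g(m)}(m))$ and $F(m)=F_{g(m)}(m)$ show that $Z$ is small. This proves the second assertion. The third follows because $\omega\subseteq M_m$ and subsets of small sets are small. ∎

## 3. Towers

A *tower of height* $1$ is a site $m$, and its top is $m$. A *tower of height $h+1$* with top $m$ is a pair $t=(m,U)$, where $U$ is an ultrafilter on $M_m$ such that $U$-almost every $x$ is a tower of height $h$ with $\operatorname{top}x<m$, and:

**(Ref)** If $A$ is $m$-definable and $m\in A$, then $\operatorname{top}x\in A$ for $U$-almost every $x$.

We call these $x$ the *children* of $t$, and write $M_t,u_t$ for $M_m,u_m$. The notation $(Qx\in t)\,\varphi(x)$ means that $\varphi(x)$ holds for $U$-almost every (a.e.) child. By (Ref), if $q\in M_t$ and $\xi<u_t$, then a.e. child $x$ has $q\in M_x$ and $\xi<u_x$. All towers belong to $H$.

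**Lemma 2.** Let $\mathcal X$ be a set of towers of height $h$ whose tops form a large set $Z$. Then some tower with top in $Z$ has a.e. child in $\mathcal X$.

*Proof.* Otherwise the finite intersection property fails at each $m\in Z$. So there is an $m$-definable $A_m\ni m$ such that no $x\in\mathcal X\cap M_m$ satisfies both $\operatorname{top}x<m$ and $\operatorname{top}x\in A_m$. Let $f(m)$ code the definition of $A_m$, and let $F(m)\in\mathcal X$ have top $m$. These functions show that $Z$ is small. ∎

### Faces

Index the layers of a tower $t$ by a finite linear order, whose greatest element $\infty$ corresponds to the top. For a nonempty set $a$ of layers we define an ultrafilter $t[a]$ on towers with layers $a$, by recursion on the height. We identify an ultrafilter with the one it generates on a larger set.

- If $\infty\notin a$, then $E\in t[a]$ iff $(Qx\in t)\,E\in x[a]$.
- If $\infty\in a$, then $t[a]$ is principal at the *face* $t{\restriction}a$. Here $t{\restriction}\{\infty\}=\operatorname{top}t$, and otherwise $t{\restriction}a=(\operatorname{top}t,\ t[a\setminus\{\infty\}])$.

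These operations are definable in $H$, so $t[a]$ concentrates on $M_t$ when $\infty\notin a$. By induction, faces are towers. To check (Ref), note that the parameters defining $A$ belong to $M_x$ for a.e. child $x$. A second immediate induction gives
$$t[a]=\lim_{x\to t[b]}x[a]\qquad(a\subseteq b).\tag{1}$$

The phrase "a.e. subtower at layer $w$" refers to the ultrafilter $t[\{v:v\le w\}]$. If $a,a'$ are sets of layers $\le w$ of equal size, write
$$a\sim_w a'\quad\text{if}\quad x[a]=x[a']\text{ for a.e. subtower $x$ at layer }w.$$
By (1), this equivalence relation is unchanged on passing to a face that retains $a,a',w$. It has two further properties.

**(F1)** If $a\sim_w a'$, then $a\sim_{w'}a'$ for all $w'\ge w$. The same holds with $a,a'$ replaced by their greatest $i$ elements.

**(F2)** If $a\sim_w a'$, the layer $w$ lies strictly above $a\cup a'$, and $\min b=w$, then $a\cup b\sim_{\max b}a'\cup b$.

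Property (F1) follows from (1). For (F2), the definition of a face gives $a\cup\{w\}\sim_w a'\cup\{w\}$. Now apply (F1) and add the remaining elements of $b$ one at a time.

### Exact and perfect towers

A tower $t$ is *exact* if it has height at most $2$, or if every $(\operatorname{top}t)$-definable relation $\Phi$ satisfies
$$(Qx\in t)(Qp\in x)\,\Phi(p,\operatorname{top}t)\iff(Qx\in t)(Qp\in x)\,\Phi(p,\operatorname{top}x).\tag{2}$$

**Lemma 3.** If a.e. subtower of $t$ at every layer, including the top, is exact, then every face of $t$ is exact.

*Proof.* Number the layers $1,\dots,h$. Fix a $(\operatorname{top}t)$-definable $\Phi$ and a nonempty set $b$ of layers. For $j>\max b$, let $\epsilon_j$ be the truth value, for a.e. subtower $y$ at layer $j$, of
$$\Phi(q,\operatorname{top}y)\text{ holds for $y[b]$-a.e. }q.$$
Let $\Phi'(p,m)$ say that $\Phi(q,m)$ holds for $p[b]$-a.e. $q$. Its parameters belong to $M_y$ for a.e. subtower $y$ at any layer. For $\max b<j<h$, exactness at layer $j+1$, applied to $\Phi'$, gives $\epsilon_{j+1}=\epsilon_j$. Hence $\epsilon_h=\epsilon_j$. This is (2) for the face with layers $b\cup\{j,h\}$. ∎

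Towers of height at most $2$ are *perfect*. A tower $t$ with layers $1,\dots,h$, where $h\ge3$, is *perfect* if it is exact, a.e. child is perfect, and
$$t[\{2,\dots,h-1\}]=t[\{1,\dots,h-2\}].\tag{3}$$
Thus (3) says that two steps down a perfect tower look like one step.

**Theorem 4.** There are perfect towers of every finite height.

The next two sections prove this. We obtain each instance of (2) or (3) by compactness and pigeonhole from much taller towers. The first task is to show that this recursion terminates.

## 4. An induction principle

A *forest* is a finite ordered forest whose nodes are labelled by natural numbers. Its nodes are listed in preorder: each node precedes its descendants, and sibling subtrees are listed from left to right. Write $\rho+\sigma$ for concatenation. Write $\langle i,\sigma\rangle$ for the tree obtained by attaching the trees of $\sigma$ to a new root labelled $i$.

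Let $v$ be the last node of a nonempty forest $\sigma$. For $N\ge1$ define $\sigma^{(N)}$ as follows.

**(R0)** If $v$ is a root labelled $0$, delete it.

**(R1)** If $v$ is labelled $0$ and has a parent $x$, delete $v$. Then replace the subtree at $x$ by $N$ copies of it, side by side.

**(R2)** Suppose $v$ is labelled $j+1$ and has an ancestor labelled at most $j$. Let $y$ be the nearest such ancestor, and let $D$ be the subtree at $y$ with $v$ deleted. Replace the subtree at $y$ by nested copies $D_1,\dots,D_N$ of $D$. The root of $D_{i+1}$ is attached to $D_i$ in the place where $v$ was attached to $D$.

In the remaining case $v$ is labelled $j+1$ and has no ancestor labelled at most $j$. We then call $\sigma$ *$j$-open*, and write $\sigma\{z\}$ for the result of replacing $v$ by the forest $z$.

**Lemma 5.** Let $\mathcal X$ be a set of forests containing the empty forest. Suppose that $\mathcal X$ contains each nonempty, non-open $\sigma$ for which every $\sigma^{(N)}$ is in $\mathcal X$. Then $\mathcal X$ contains every forest whose roots are labelled $0$.

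*Proof.* We use Buchholz's method of iterated inductive definitions. By recursion on $i$, call a set *$i$-closed* if it satisfies the hypotheses of the lemma and, for each $j<i$, contains a $j$-open $\sigma$ whenever it contains $\sigma\{z\}$ for all $z\in W_j$. Let $W_i$ be the least $i$-closed set. Then $W_0\subseteq W_1\subseteq\cdots$.

If $\rho\in W_i$, then $\{\sigma:\rho+\sigma\in W_i\}$ is $i$-closed. Hence $W_i$ is closed under concatenation.

Fix $r$. We claim that
$$W^*=\{\sigma:\langle i,\sigma\rangle\in W_i\text{ for all }i\le r\}$$
is $r$-closed. It contains the empty forest, because $\langle0,\emptyset\rangle^{(N)}=\emptyset$ and $\langle j+1,\emptyset\rangle\{z\}=z$. Suppose the premises of a closure rule for $\sigma$ lie in $W^*$, and let $i\le r$.

- If (R0) applies to $\sigma$, then $\langle i,\sigma\rangle^{(N)}$ is a concatenation of copies of $\langle i,\sigma^{(1)}\rangle\in W_i$.
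- If (R1) or (R2) applies, then $\langle i,\sigma\rangle^{(N)}=\langle i,\sigma^{(N)}\rangle\in W_i$.
- If $\sigma$ is $j$-open and $j<i$, then $\langle i,\sigma\rangle$ is $j$-open. For $z\in W_j$ we have $\langle i,\sigma\rangle\{z\}=\langle i,\sigma\{z\}\rangle\in W_i$.
- If $\sigma$ is $j$-open and $i\le j$, put $z_0=\emptyset$ and $z_{N+1}=\langle i,\sigma\{z_N\}\rangle$. By induction $z_N\in W_i\subseteq W_j$. Also $\langle i,\sigma\rangle^{(N)}=z_N$.

In every case $\langle i,\sigma\rangle\in W_i$. This proves the claim, so $W_r\subseteq W^*$.

By induction on size, every forest with labels at most $r$ is in $W_r$. Indeed, if $\rho,\sigma\in W_r$ and $i\le r$, then $\rho+\langle i,\sigma\rangle\in W_r$. Since $r$ was arbitrary, $\langle0,\sigma\rangle\in W_0$ for every $\sigma$. Finally, $W_0$ is closed under concatenation and $W_0\subseteq\mathcal X$. ∎

## 5. Existence of perfect towers

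Write $\ell(v)$ for the label of a node $v$ and $v^-$ for its parent. A *template* is a forest whose roots are labelled $0$ and whose other nodes satisfy $\ell(v)\le\ell(v^-)+1$. A template is never open, and if $\tau$ is a template then so is each $\tau^{(N)}$.

Let $C(v)$ consist of $v$ and its ancestors, and let $C_i(v)$ consist of the last $i$ elements of $C(v)$. In a template, $|C(v)|>\ell(v)$.

Let $Z$ be a set of sites. A *$Z$-realization* of a template $\tau$ is a tower $t$ whose layers are the nodes of $\tau$ in preorder, followed by $\infty$, satisfying the following conditions. Here $v^+$ is the layer immediately after $v$.

- At every layer, a.e. subtower has its top in $Z$.
- $(E_v)$, for each node $v$: $t[C(v)]$-a.e. tower is exact.
- $(B_v)$, for each node $v$ with $\ell(v)=i>0$: $\ C_i(v)\sim_{v^+}C_i(v^-)$.

Call $\tau$ *realizable* if it has a $Z$-realization for every large $Z$. In that case, all sites in a large $Z$, apart from a small set, are tops of $Z$-realizations. Otherwise we could apply realizability to the set of exceptions.

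**Proposition 6.** Every template is realizable.

*Proof.* We use Lemma 5, for the set of forests that are either realizable templates or not templates. Any site in $Z$ realizes the empty template. So let $\tau$ have last node $v$, and assume that every $\tau^{(N)}$ is realizable.

**Case 1: $\ell(v)=0$.** Here $\tau^{(1)}$ is $\tau$ with $v$ deleted. Name the top layer of its realizations $v$.

*Claim.* For every large $Z$, there is a $Z$-realization $s$ of $\tau^{(1)}$ such that $s{\restriction}C(v)$ is exact.

Given the claim, the tops of such $s$ cover $Z$ apart from a small set. Lemma 2 then gives a $Z$-realization of $\tau$.

The claim is immediate if $|C(v)|\le2$. Otherwise put $x=v^-$ and $p=x^-$, and suppose that the claim fails for $Z$.

For $m\in Z$, let $K_m$ be the set of ultrafilters $U$ on $M_m$ for which $s=(m,U)$ is a $Z$-realization of $\tau^{(1)}$. Each map $U\mapsto s[a]$, with $v\notin a$, is continuous. Thus $K_m$ is closed in the Stone space, and each instance of (2) for $s{\restriction}C(v)$ is a clopen condition on it. By compactness there are finitely many $m$-definable relations $\Phi_1,\dots,\Phi_r$ such that no $U\in K_m$ satisfies all the corresponding instances. By Lemma 1, this list is the same for all $m$ in a large set $Z'\subseteq Z$.

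For a tower $y$ having $C(p)$ among its non-top layers, define $\operatorname{val}(y)\in2^r$ by
$$\operatorname{val}(y)(i)=1\iff\Phi_i(q,\operatorname{top}y)\text{ for $y[C(p)]$-a.e. }q .$$
The $r$ instances of (2) say that $\operatorname{val}(s)=\operatorname{val}(y)$ for a.e. subtower $y$ of $s$ at layer $x$.

Take a $Z'$-realization of $\tau^{(N)}$ with $N>2^r$. Let $x_1,\dots,x_N$ be the copies of $x$. At each layer $x_i$ the function $\operatorname{val}$ is a.e. constant. Choose $e<d$ for which these constants agree.

Now take a subtower at layer $x_d$. Form its face $s$ on the nodes preceding $x_1$, the nodes of the $e$-th copy, and $x_d$. By (1) and (F1), for a.e. choice of the subtower, $s$ is a $Z'$-realization of $\tau^{(1)}$ and satisfies all $r$ instances of (2). Since its top is in $Z'$, this is a contradiction.

**Case 2: $\ell(v)=j+1$.** Let $y$ and $D$ be as in (R2), and put $p=v^-$. Then $\ell(y)=j$, and all later nodes on the path from $y$ to $p$ have labels at least $j+1$. For $w\in D$, let $w_e$ be its copy in $D_e$.

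Let $t$ be a $Z$-realization of $\tau^{(N)}$, and let $e<d\le N$. Define an increasing map $f$ from the nodes of $\tau$ to those of $\tau^{(N)}$ by
$$f(w)=w\ \ (w\text{ before }y),\qquad f(w)=w_e\ \ (w\in D),\qquad f(v)=y_d .$$
Regard $t_{e,d}=t{\restriction}(f(\tau)\cup\{\infty\})$ as a tower with layers $\tau\cup\{\infty\}$. We show that it satisfies every requirement for a $Z$-realization of $\tau$, except possibly $(B_v)$.

The requirement on tops is clear. Each $(E_w)$ follows from Lemma 3, because $f(C(w))\subseteq C(f(w))$. The conditions $(B_w)$ for $w$ before $y$ follow from (F1).

All labels on the path from $y_1$ to $p_N$ are at least $j$. If $j>0$, the conditions $(B)$ along this path and (F1) give, in $t$,
$$C_j(y_e^-)\sim_{y_e}C_j(y^-),\qquad C_j(y_d^-)\sim_{y_d}C_j(p_e).\tag{4}$$
If $w\in D$ has distance $\delta$ from $y$, it follows that
$$f(C_i(w))\sim_{w_e}C_i(w_e)\qquad(1\le i\le j+\delta+1).\tag{5}$$
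For $i\le\delta+1$ the two sets are equal. For larger $i$, use the first part of (4), (F1) and (F2).

Let $w\in D$ have a positive label. If $w\ne y$, then $\ell(w)\le j+\delta$. So (5) applies with $i=\ell(w)$ to both $w$ and $w^-$, and $(B_{w_e})$ for $t$ gives $(B_w)$ for $t_{e,d}$. If $w=y$, the same conclusion follows from (5) for $y$ and the first part of (4).

It remains to compute the two sides of $(B_v)$. We have
$$f(C_{j+1}(p))\sim_\infty C_{j+1}(y_e),\qquad f(C_{j+1}(v))\sim_\infty C_{j+1}(y_d).\tag{6}$$
The first relation follows from (5) for $p$ and the conditions $(B)$ on the path from $y_e$ to $p_e$. The second is trivial if $j=0$. If $j>0$, then (5) and (4) give $f(C_j(p))\sim_{y_d}C_j(y_d^-)$, and we add $y_d$ by (F2).

Now fix a large $Z$. By Lemma 1, some $m\in Z$ is the top of a $Z$-realization of $\tau^{(N)}$ for every $N$. Let $K$ be the closed set of ultrafilters $U$ on $M_m$ for which $s=(m,U)$ satisfies all requirements for $\tau$ except possibly $(B_v)$. Condition $(B_v)$ says that $s[C_{j+1}(v)]$ and $s[C_{j+1}(p)]$ agree on every $E\subseteq M_m$. For each $E$ this is a clopen condition.

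Given $E_1,\dots,E_r$, take a $Z$-realization $t$ of $\tau^{(N)}$ with top $m$ and $N>2^r$. Choose $e<d$ such that $t[C_{j+1}(y_e)]$ and $t[C_{j+1}(y_d)]$ agree on these $r$ sets. By (6), $t_{e,d}$ gives a member of $K$ satisfying the $r$ conditions. By compactness, some member of $K$ satisfies $(B_v)$. ∎

*Proof of Theorem 4.* Realize the path with nodes $1,\dots,h$, in which node $i$ has label $i-1$. For $3\le i\le h$, conditions $(E_i)$ and $(B_{i-1})$ say that a.e. subtower at layer $i$ is exact and satisfies (3). By induction on $i$, a.e. subtower at layer $i$ is perfect. ∎

## 6. Every pattern is red

For towers, write $s\prec t$ if $s\in M_t$ and $u_s<u_t$. This relation is transitive, and children of $t$ precede $t$. If $s\prec t$, then $s\prec t'$ for a.e. child $t'$ of $t$.

A *position* for tokens $1,\dots,r$ is a sequence $(t_1,\dots,t_r)$ of perfect towers with $t_i=t_j$ or $t_i\prec t_j$ whenever $i<j$. Its *blocks* are the maximal intervals of tokens carrying the same tower.

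A *move* is a nonempty initial segment $I$ of a block. Playing it replaces the tower carried by the tokens in $I$ by a single child of that tower. For a.e. child, the result is a position in which $I$ is a block. A *word* is a finite sequence of successively legal moves. It is *complete* if all blocks are singletons at the end. Legality and completeness depend only on the initial blocks. We evaluate a word only at positions whose towers are taller than the length of the word.

Define by recursion when a complete word is *blue* at a position.

- The empty word is blue if $\{u_{t_1},\dots,u_{t_r}\}$ is blue.
- The word $Iw$ is blue if $w$ is blue at a.e. result of playing $I$.

For a fixed word this property is definable in $H$ from $c$. For a word of length $l$, it depends only on the faces formed by the top $l+1$ layers of the towers. If a token does not move, it depends on that token's tower $t_i$ only through $u_{t_i}$.

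For three tokens, a complete word that is not blue is *red*. The possible moves are
$$X=\{1\},\quad Y=\{2\},\quad Z=\{3\},\quad J=\{1,2\},\quad K=\{2,3\},\quad L=\{1,2,3\}.$$

**Lemma 7.** The following changes preserve the colour of a complete three-token word.

(a) Replacing two consecutive equal moves $II$ by $I$.

(b) Deleting all occurrences of $Z$.

(c) Replacing $Y$ by $KY$ at a point where the blocks are $\{1\},\{2,3\}$.

*Proof.* In each case it suffices to compare the colours at the position where the change occurs.

(a) Let $l$ moves follow $II$, and let $t$ be the tower being moved. By (3), the top $l+1$ layers of a child of $t$ and those of a grandchild of $t$ are distributed according to the same ultrafilter. The colour of the remaining word depends only on these layers and on the other tokens' towers.

(b) Consider the last $Z$. When it is played, token $3$ is alone in its block, with tower $t$, and it never moves afterwards. The other two towers belong to $M_t$. So the colour of the remaining word is a $(\operatorname{top}t)$-definable function of the top of the third tower. By (Ref), this $Z$ can be deleted. Repeat.

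(c) By (b), assume that $Z$ does not occur. Let the position be $(s,t,t)$, so that $s\in M_t$. Let $\Phi(y,m)$ say that the word following $Y$ is blue when the first two towers are $s,y$ and the third point is $u_m$. This relation is $(\operatorname{top}t)$-definable. Exactness, followed by (3) as in part (a), gives
$$\begin{aligned}(Qt'\in t)(Qy\in t')\,\Phi(y,\operatorname{top}t')&\iff(Qt'\in t)(Qy\in t')\,\Phi(y,\operatorname{top}t)\\&\iff(Qy\in t)\,\Phi(y,\operatorname{top}t).\end{aligned}$$
The first statement evaluates the word with $KY$, and the last evaluates the word with $Y$. ∎

**Lemma 8.** Every complete three-token word beginning with $L$ is red at $(t,t,t)$, for every sufficiently tall perfect $t$.

*Proof.* The first move other than $L$ is $J$ or $X$. By Lemma 7 we may therefore assume that the word has one of the forms
$$LJ(XY)^bXE\quad(E\text{ empty or }Y),\tag{I}$$
$$L(XK)^aY(XY)^bE\quad(E\text{ empty or }X),\tag{II}$$
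where $a\ge1$ and $b\ge0$.

For each form we construct a complete word on $n$ tokens whose restriction to every triple $i<j<l$ reduces to that form by Lemma 7(a),(b). To restrict a word, intersect each move with the triple and discard the empty moves.

This suffices. Ultrafilter quantifiers commute with finite conjunctions. So if the given word were blue at a sufficiently tall $t$, the $n$-token word would be blue at $(t,\dots,t)$. Choosing children successively would then give a blue chain of size $n$.

*Form (I).* Define words $\Sigma_h$ on the tokens $1,\dots,h$. Let $\Sigma_1$ be empty. For $h\ge2$, let
$$\Sigma_h=\big(\{1,\dots,h-1\}\,\{h\}\big)^b\ \{1,\dots,h-1\}\ \Sigma_{h-1}\ E_h,$$
where $E_h$ is empty if $E$ is empty, and $E_h=\{h\}$ otherwise. Use the word $\{1,\dots,n\}\,\Sigma_n$.

Restrict this word to $i<j<l$ and delete the $Z$'s. The moves before $\Sigma_l$ give a nonempty run of $L$'s. The moves from the start of $\Sigma_l$ to the start of $\Sigma_j$ give a nonempty run of $J$'s. Then $\Sigma_j$ gives $(XY)^bX$, possibly further $X$'s, and $E$. Nothing follows, so the restriction reduces to (I).

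*Form (II).* First play $\{1,\dots,n\}$. Then, for $h=1,\dots,n-1$ in turn, play
$$\big(\{h\}\,\{h+1,\dots,n\}\big)^a .$$
Restrict to $i<j<l$. Stages $h<i$ give $L$'s, and stage $i$ gives $(XK)^a$. Stages $i<h<j$ give $K$'s, stage $j$ gives $(YZ)^a$, and later stages give only $Z$'s. So far, then, the restriction reduces to $L(XK)^aY$.

Next play $(\{1\}\{2\}\cdots\{n\})^b$, which appends $(XY)^b$. If $E=X$, finish with $\{n\}\{n-1\}\cdots\{1\}$. This appends $YX$, and its $Y$ merges with the preceding $Y$. ∎

## 7. Forcing a red set

Fix $k\ge1$. By Theorem 4, choose a perfect tower $t''$ tall enough for Lemma 8 to apply to all words of length at most $3k+2$. Apply that lemma to words beginning with $LL$ and with $LJ$. We obtain a perfect child $t'$ of $t''$ and a perfect child $t$ of $t'$ such that
$$\text{every complete word of length at most $3k$ at $(t,t,t)$ or at $(t,t,t')$ is red.}\tag{7}$$

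In setting 1 we also use positions $(t_1,t_2,z)$, in which the third token stays at an ordinal $z>u_{t_2}$. Let $B^*$ be the set of $z\in S$ above $u_t$ such that every complete word of length at most $2k$ not moving token $3$ is red at $(t,t,z)$.

Then $B^*\in M_{t'}$, and $u_{t'}\in B^*$ by (7). Also $u_{t'}\notin M_{t'}$ by (Ref), so $u_{t'}=M_{t'}\cap\omega_1$. Thus $B^*$ meets every club in $M_{t'}$, and by elementarity it is stationary. In setting 2, put $B^*=\emptyset$.

Order the set $\Omega=\omega^{\le k}$ of sequences of length at most $k$ by the Kleene–Brouwer order $\lhd$. A proper extension of $\sigma$ precedes $\sigma$, and incomparable sequences are ordered lexicographically. Both $\Omega$ and each set
$$\Omega_N=\{\emptyset\}\cup\{\sigma\ne\emptyset:\sigma(0)\ge N\}$$
have order type $\omega^k+1$.

A condition in the poset $\mathbb P$ is a pair $(\langle t_\sigma:\sigma\in F\rangle,e)$ with the following properties.

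1. $F\subseteq\Omega$ is finite, contains $\emptyset$, and is closed under parents and earlier siblings.
2. $t_\emptyset=t$. Each $t_\sigma$ is perfect, of height $\operatorname{height}(t)-|\sigma|$. If $\sigma\lhd\rho$, then $t_\sigma\prec t_\rho$.
3. Let $\sigma_1\unlhd\sigma_2\unlhd\sigma_3$ belong to $F$. Then every complete word at $(t_{\sigma_1},t_{\sigma_2},t_{\sigma_3})$ that moves each token $i$ at most $k-|\sigma_i|$ times is red.
4. $e$ is a finite partial function from $B^*$ to $\omega$. If $z\in\operatorname{dom}e$ and $\sigma_1\unlhd\sigma_2$ belong to $F\cap\Omega_{e(z)}$, then clause 3 holds at $(t_{\sigma_1},t_{\sigma_2},z)$ for words that do not move token $3$.

Order $\mathbb P$ by extension. By (7) it is nonempty.

**The poset is ccc.** Every $t_\sigma$ belongs to $M_t\cup\{t\}$, so there are only countably many first coordinates. Conditions with the same first coordinate are compatible whenever their second coordinates are compatible functions. The $\Delta$-system lemma now applies.

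**Any $z\in B^*$ can be added to $\operatorname{dom}e$.** Choose $e(z)$ so large that $F\cap\Omega_{e(z)}=\{\emptyset\}$. Clause 4 then holds by the definition of $B^*$.

**The next child can always be added.** Let $\sigma\in F$ with $|\sigma|<k$, and let $\sigma'$ be its first immediate extension outside $F$. We claim that a.e. child of $t_\sigma$ can serve as $t_{\sigma'}$.

In $F\cup\{\sigma'\}$, the sequence $\sigma'$ is the immediate $\lhd$-predecessor of $\sigma$. So clause 2 holds for a.e. child.

Consider a new instance of clause 3 or 4, with word $w$. Let $I$ be the set of tokens indexed by $\sigma'$. Replacing $\sigma'$ by $\sigma$ gives an old position at which $I$ is a legal move. The word $Iw$ respects the bounds on the numbers of moves at that position. For clause 4, note also that $\sigma'\in\Omega_{e(z)}$ implies $\sigma\in\Omega_{e(z)}$. Hence $Iw$ is red at the old position. This says exactly that $w$ is red at the new position for a.e. child. There are finitely many new instances, so the claim follows.

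By (Ref), we can also place $u_{t_{\sigma'}}$ above any prescribed $\xi<u_{t_\sigma}$.

Consequently there are countably many dense sets such that any filter meeting them defines $t_\sigma$ for all $\sigma\in\Omega$ and, whenever $|\sigma|<k$, makes the points $u_{t_{\sigma^\frown i}}$ cofinal below $u_{t_\sigma}$. Clause 3 for the empty word shows that
$$\{u_{t_\sigma}:\sigma\in\Omega\}\ \text{ is a red chain of type }\ \omega^k+1.\tag{8}$$

### Proof of Theorem B

(a) By $\mathrm{MA}(\aleph_1)$, take a filter that also meets the $\aleph_1$ dense sets putting each $z\in B^*$ into $\operatorname{dom}e$. It defines a function $e:B^*\to\omega$. Choose $N$ such that $B=e^{-1}(N)$ is stationary, and put
$$A=\{u_{t_\sigma}:\sigma\in\Omega_N\}.$$
The set $A$ is red and has type $\omega^k+1$. It is closed by the cofinality requirement. By clause 4, $A\cup\{z\}$ is red for every $z\in B$.

(b) Pass to a ccc extension satisfying $\mathrm{MA}(\aleph_1)$. There $S$ is still stationary, and there is still no blue set of size $n$. Apply (a). By Friedman's theorem [F], every stationary subset of $\omega_1$ contains closed sets of every countable successor type. So we may shrink $B$ to a closed set of type $\beta+1$.

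Now $A\cup B\subseteq\delta$ for some $\delta<\omega_1$. The existence of such $A,B\subseteq\delta$ is a $\Sigma^1_1$ statement about a ground-model real coding $\delta$, $\beta$, $S\cap\delta$ and the colouring below $\delta$. By Mostowski absoluteness it holds in the ground model. ∎

### Proof of Theorem A

We use Todorčević's reduction to trees [T2], and include the argument. Let $T$ be the tree of well-ordered subsets of $P$ that have a maximum, ordered by end-extension. We show that $T$ is non-special.

Suppose that $h:T\to\omega$ is injective on chains. Well-order $T$ so that $h$ is nondecreasing. Given $x\in P$, let $s_0$ be the least node with maximum at most $x$. While $\max s_i<x$, let $s_{i+1}$ be the least proper end-extension of $s_i$ with maximum at most $x$.

The values $h(s_i)$ strictly increase. The process stops after finitely many steps, since otherwise $\bigcup_i s_i\cup\{x\}$ would be a candidate at every step and its $h$-value would bound them all. Colour $x$ by the length of its sequence. If $x<y$ have the same colour, then the sequence of $y$ is lexicographically smaller than that of $x$. So no colour class contains an increasing $\omega$-sequence, contrary to $P\to(\omega)^1_\omega$.

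The map $\max:T\to P$ is strictly increasing, so colourings of $P$ pull back to $T$ and homogeneous chains push forward. If $T$ has an uncountable chain, use setting 1. Otherwise use setting 2. In either case, if there is no blue chain of size $n$, a filter meeting the countably many dense sets above gives (8). Every $\alpha<\omega^\omega$ is smaller than some $\omega^k$, so $P\to(\alpha,n)^3$. ∎

**Remark.** The conclusion of Theorem B(a) fails under CH, already for $n=4$. List the countably infinite subsets of $\omega_1$ as $\langle A_\xi:\xi<\omega_1\rangle$. For each $z<\omega_1$, choose a matching $G_z$ on $z$ with an edge inside every $A_\xi\subseteq z$ with $\xi<z$. Colour $x<y<z$ blue iff $\{x,y\}\in G_z$. There is no blue set of size four. Yet for each countably infinite $A$, only countably many $z$ make $A\cup\{z\}$ red.

## References

[AGHKM] U. Andrews, I. Goldbring, S. Hachtman, H. J. Keisler, D. Marker, *Scattered sentences have few separable randomizations*, arXiv preprint, 2017.

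[BH] J. Baumgartner, A. Hajnal, *A proof (involving Martin's axiom) of a partition relation*, Fund. Math. 78 (1973), 193–203.

[Br] A. M. Brodsky, *A theory of stationary trees and the balanced Baumgartner–Hajnal–Todorcevic theorem for trees*, arXiv:1312.4700.

[Bu] W. Buchholz, *An independence result for $(\Pi^1_1\text{-CA})+\mathrm{BI}$*, Ann. Pure Appl. Logic 33 (1987), 131–155.

[ER] P. Erdős, R. Rado, *A partition calculus in set theory*, Bull. Amer. Math. Soc. 62 (1956), 427–489.

[F] H. Friedman, *On closed sets of ordinals*, Proc. Amer. Math. Soc. 43 (1974), 190–192.

[J1] A. L. Jones, *More on partitioning triples of countable ordinals*, Proc. Amer. Math. Soc. 135 (2007), 1197–1204.

[J2] A. L. Jones, *Partitioning triples and partially ordered sets*, Proc. Amer. Math. Soc. 136 (2008), 1823–1830.

[J3] A. L. Jones, *Even more on partitioning triples of countable ordinals*, Proc. Amer. Math. Soc. 146 (2018), 3529–3539.

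[MP1] E. C. Milner, K. Prikry, *A partition theorem for triples*, Proc. Amer. Math. Soc. 97 (1986), 488–494.

[MP2] E. C. Milner, K. Prikry, *A partition relation for triples using a model of Todorčević*, Discrete Math. 95 (1991), 183–191.

[T1] S. Todorčević, *Stationary sets, trees and continuums*, Publ. Inst. Math. (Beograd) 29(43) (1981), 249–262.

[T2] S. Todorčević, *Partition relations for partially ordered sets*, Acta Math. 155 (1985), 1–25.
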